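\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\S{\mathbb S}
\def\F{\mathcal F}
\def\cc{\mathfrak c}
\def\f{\frac}
\def\one{\mathbf 1}

\title{Optimizers and Sharp Constants of the Hardy-Lieb-Thirring Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Hardy-Lieb-Thirring inequality of Ekholm and Frank,
\[
\sum_{i\ge1}\Big|\lambda_i\Big(-\Delta-\f{(d-2)^2}{4|x|^2}-V\Big)\Big|^s\le C_{s,d}\int_{\R^d}V_+^{s+\f d2}dx,
\]
with no restriction on the number of eigenvalues. We prove that it has an optimizer for every $d\ge3$ and $s>0$. We show that $C_{s,d}$ equals the one-particle constant for $s=1$ in all dimensions $d\ge4$, and for small $s$ in all dimensions $d\ge3$. This equality fails for large $s$. As $d\to\infty$, the transition occurs at $s\sim\f12\log(j_1/j_0)\,d/\log d$, where $j_0$ and $j_1$ are the first positive zeros of the Bessel functions $J_0$ and $J_1$.
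\end{abstract}

\section{Introduction}

Let $d\ge3$, $s>0$ and $c_*:=(d-2)^2/4$. Throughout the paper we write
\[
p:=s+\f d2,\qquad p':=\f p{p-1},\qquad H:=-\Delta-\f{c_*}{|x|^2},
\]
where $H\ge0$ is the Friedrichs extension, with form domain $\mathcal Q$. Ekholm and Frank \cite{EF06} proved the Hardy-Lieb-Thirring inequality
\begin{equation}\label{hlt}
\F(V):=\sum_{i\ge1}|\lambda_i(H-V)|^s\le C_{s,d}\int_{\R^d}V^pdx,\qquad 0\le V\in L^p(\R^d),
\end{equation}
and left the value of the best constant $C_{s,d}$ open. Here $\lambda_i$ is the $i$-th negative eigenvalue, or zero if there are fewer than $i$ of them.

If $H$ is replaced by $-\Delta$, then \eqref{hlt} becomes the Lieb-Thirring inequality \cite{LT76}. Its best constant $L_{s,d}$ is usually compared with $L^{\rm cl}_{s,d}:=(4\pi)^{-d/2}\Gamma(s+1)/\Gamma(p+1)$. By \cite{AL78,FHJN,FLS07,HLW,LW00},
\begin{equation}\label{known}
\f{L_{s,d}}{L^{\rm cl}_{s,d}}\le
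\begin{cases}
10.332,&s>0,\\ 4,&s\ge1/2,\\ 1.456,&s\ge1,\\ 1,&s\ge3/2.
\end{cases}
\end{equation}
Recently, Read and Schulz \cite{RS26} lowered the bound at $s=1$ to $2/\sqrt3$, and the one-dimensional Lieb-Thirring conjecture was settled in \cite{OAI26,RS26}. These works do not treat the Hardy term, and we shall not need them.

Let $C^{(N)}_{s,d}$ denote the best constant in \eqref{hlt} when the sum is restricted to $i\le N$, so that $C^{(N)}_{s,d}\uparrow C_{s,d}$. The case $N=1$ is well understood (cf. \cite{CGW,MNN}). If $Q\in\mathcal Q$ is the unique positive radial solution of $HQ+Q=Q^{2p'-1}$, then $V=Q^{2/(p-1)}$ is an optimizer, and
\begin{equation}\label{one}
C^{(1)}_{s,d}=\Big(\int_{\R^d}Q^{2p'}dx\Big)^{-1}.
\end{equation}
Chen, Guo and Wu \cite{CGW} proved that $C^{(N)}_{s,d}$ is attained for each finite $N$. Their work follows that of Frank, Gontier and Lewin \cite{FGL} on $-\Delta$; see \cite{CY26} for the fractional Laplacian. They also asked whether $C_{s,d}=C^{(N)}_{s,d}$ for some finite $N$. To our knowledge, neither the attainment nor the value of $C_{s,d}$ was known for any pair $(s,d)$.

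Our first result removes the rank restriction from the existence theorem of \cite{CGW}, in the whole range of parameters.

\begin{Theorem}\label{T1}
Let $d\ge3$ and $s>0$. Then $C_{s,d}>L_{s,d}$, and $C_{s,d}$ is attained. More precisely, if $V_n\ge0$, $\|V_n\|_p=1$ and $\F(V_n)\to C_{s,d}$, then a subsequence of $\{V_n\}$ converges strongly in $L^p(\R^d)$ to an optimizer of \eqref{hlt}.
\end{Theorem}

The second result gives the sharp constant for the sum of the eigenvalues.

\begin{Theorem}\label{T2}
Let $d\ge4$. Then $C_{1,d}=C^{(1)}_{1,d}$. Equivalently, all $L^2$-orthonormal functions $u_1,\dots,u_N\in\mathcal Q$ satisfy the sharp inequality
\[
\sum_{j=1}^N\langle u_j,Hu_j\rangle\ge\f d{d+2}\Big(\f{d+2}2\,C^{(1)}_{1,d}\Big)^{-\f2d}\int_{\R^d}\Big(\sum_{j=1}^N|u_j|^2\Big)^{1+\f2d}dx .
\]
\end{Theorem}

For general exponents, let $j_0=2.4048\ldots$ and $j_1=3.8317\ldots$ be the first positive zeros of $J_0$ and $J_1$, and set $\ell_*:=\log(j_1/j_0)=0.4658\ldots$

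\begin{Theorem}\label{T3}
Let $d\ge3$ and $s>0$.
\begin{enumerate}
\item[(1)] For each $\ell<\ell_*$ there is $\sigma_0>0$, depending only on $\ell$, such that $C_{s,d}=C^{(1)}_{s,d}$ whenever $s\le\sigma_0p$ and $s\log p\le\ell p$.
\item[(2)] For each $\ell>\ell_*$ there is $p_0$, depending only on $\ell$, such that $C^{(2)}_{s,d}>C^{(1)}_{s,d}$ whenever $p\ge p_0$ and $s\log p\ge\ell p$.
\end{enumerate}
\end{Theorem}

Thus, in every dimension $d\ge3$, the constant $C_{s,d}$ is given by \eqref{one} for all small $s$, and it is strictly larger for all large $s$. Moreover, given $\delta>0$ and $d$ large, equality holds for all $s\le(\f{\ell_*}2-\delta)\f d{\log d}$ and fails for all $s\ge(\f{\ell_*}2+\delta)\f d{\log d}$. In the ranges of Theorems \ref{T2} and \ref{T3}(1), the problem of \cite{EF06} is solved, and the question of \cite{CGW} has a positive answer with $N=1$. This is opposite to the behavior of $-\Delta$, for which no finite rank is optimal when $s>\max\{0,2-d/2\}$, see \cite{FGL}.

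As in \cite{EF06}, we separate the radial functions from their orthogonal complement. The difficulty is that this must cost nothing at the optimizer. We therefore prove a radial inequality in which $V^p$ is replaced by a function that agrees with it where $|x|^2V$ is small, and grows more slowly elsewhere. The gain pays for all the non-radial modes. The radial inequality is obtained by removing one eigenvalue at a time and moving the rest of the potential back to the origin. Cutting the line into intervals that carry one eigenvalue each goes back to Weidl \cite{W96}.

\begin{Remark}
The case $s=1$, $d=3$ of Theorem \ref{T2} remains open: the constants in our estimate of the non-radial modes are not good enough there. In the range of Theorem \ref{T3}(2), we do not determine $C_{s,d}$, nor whether its optimizers have finitely many eigenvalues.
\end{Remark}

The paper is organized in the following way. Section \ref{S2} collects estimates for the radial operator. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}, respectively.

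\section{Estimates for the Radial Operator}\label{S2}

Let $d\omega$ be the normalized measure on $\S^{d-1}$. For $u(r\omega)=|\S^{d-1}|^{-1/2}r^{1-d/2}f(r,\omega)$ we have
\[
\|u\|_2^2=\iint|f|^2r\,dr\,d\omega,\qquad \langle u,Hu\rangle=\iint\Big(|\partial_rf|^2+\f{|\nabla_\omega f|^2}{r^2}\Big)r\,dr\,d\omega .
\]
Hence $H$ acts on radial functions as $h:=-\partial_r^2-r^{-1}\partial_r$, the radial Laplacian of $\R^2$, whose form in $L^2(r\,dr)$ is $T[v]:=\int_0^\infty|v'|^2r\,dr$. We always write $W:=r^2V$, and we set
\[
\cc:=|\S^{d-1}|\,C^{(1)}_{s,d},\qquad \sigma:=\f sp,\qquad \alpha:=\f s{p-1}\in(0,1).
\]
The definition of $C^{(1)}_{s,d}$ gives, for radial $V\ge0$,
\begin{equation}\label{rad1}
|\lambda_1(h-V)|^s\le\cc\int_0^\infty W^pr^{-2s-1}dr .
\end{equation}
If the right-hand side equals $1$ and $v$ is real with $\int v^2r\,dr=1$, then $\int Vv^2r\,dr\le1+T[v]$. Taking the supremum over such $V$, we get
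\begin{equation}\label{dual}
\int_0^\infty(r^{2s}v^2)^{p'}r^{-2s-1}dr\le\cc^{\,p'-1}\big(1+T[v]\big)^{p'} .
\end{equation}

\begin{Lemma}\label{L21}
We have
\begin{equation}\label{low1}
\cc\ge2^d\,\f{s^s(d/2)^{d/2}}{p^p}\,\Gamma(2\alpha)^{p-1}(p')^{-2s}.
\end{equation}
Moreover, for each $A>j_0^2$ there are $\Lambda,\sigma_A>0$, depending only on $A$, such that
\begin{equation}\label{low2}
\cc^{-1}\le\Lambda\sigma^{-1}(A\sigma^2)^p\qquad\text{if }\sigma\le\sigma_A .
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} Inserting $v=2\beta e^{-\beta r}$ with $\beta^2=d/(2s)$ into \eqref{dual} gives \eqref{low1}.

The function $\varphi(\tau)=J_0(j_0e^\tau)$ satisfies $\int_{-\infty}^0\varphi'^2=j_0^2\int_{-\infty}^0e^{2\tau}\varphi^2$. Choose $\Lambda$ such that $\delta:=A\int_{-\Lambda}^0e^{2\tau}\varphi^2-\int_{-\infty}^0\varphi'^2>0$. Take $W=A\sigma^2r^{2\sigma}\one_{(e^{-\Lambda/\sigma},1)}$ and $v=\varphi(\sigma\log r)\one_{(0,1)}$. Then $T[v]-\int Vv^2r\,dr=-\sigma\delta$, while $\int v^2r\,dr=O(\sigma^2)$. So $\lambda_1(h-V)\le-1$ for small $\sigma$, and \eqref{rad1} yields \eqref{low2}.\qed

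\medskip
We call a radial potential \emph{admissible} if it is non-negative, bounded, and has bounded support. For such $V$, let $v_0$ be the solution of $(h-V)v_0=0$ with $v_0(0)=1$. If $V\not\equiv0$, then $v_0$ has a zero and $h-V$ has a negative eigenvalue. Below, $K_0$ is the modified Bessel function and $\gamma_E$ is Euler's constant.

\begin{Lemma}\label{L22}
Let $V$ be admissible and $0<a\le\infty$. Suppose that $h-V$ on $(0,a)$, with Neumann condition at $a$ if $a<\infty$, has lowest eigenvalue $-1$ and ground state $v>0$. Then
\begin{equation}\label{logder}
\f{v'}v\ge\f{K_0'}{K_0}\ge-1-\f1{2r}\quad\text{on }(0,a),
\end{equation}
and every zero of $v_0$ in $(0,a)$ is at least $a_*:=2e^{-\gamma_E}>1.12$.
\end{Lemma}

\noindent{\bf Proof.} The function $r(v'K_0-vK_0')$ has derivative $-rVvK_0\le0$ and is non-negative at $a$. This gives the first inequality of \eqref{logder}. The second is standard, and follows by comparing $K_0$ with $r^{-1/2}e^{-r}$ in the same way.

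The function $\chi=v_0/v$ solves $-(rv^2\chi')'=rv^2\chi$. Similarly, $\chi_*=\log(a_*/r)/K_0$ solves $-(rK_0^2\chi_*')'=rK_0^2\chi_*$. The expansion of $K_0$ at the origin shows that $rK_0^2\chi_*'\to0$ as $r\to0$, so $\chi_*'<0$ on $(0,a_*)$. By \eqref{logder}, it follows that $-(rv^2\chi_*')'\ge rv^2\chi_*$ there. If the first zero $r_0$ of $v_0$ were less than $\min\{a,a_*\}$, then $rv^2(\chi'\chi_*-\chi\chi_*')$ would be non-decreasing on $(0,r_0)$, zero at $0$ and negative at $r_0$. This is impossible.\qed

\section{Existence of Optimizers}\label{S3}

The compactness in Theorem \ref{T1} comes from the following strict inequality.

\begin{Lemma}\label{L31}
For all $d\ge3$ and $s>0$, we have $C^{(1)}_{s,d}>L_{s,d}$.
\end{Lemma}

\noindent{\bf Proof.} Put $g(x)=\Gamma(x+1)(e/x)^x$. Since
\begin{equation}\label{cl}
|\S^{d-1}|L^{\rm cl}_{s,d}=\f{2^{1-d}\,\Gamma(s+1)}{\Gamma(d/2)\Gamma(p+1)},
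\end{equation}
we obtain from \eqref{low1} that
\[
\f{C^{(1)}_{s,d}}{L^{\rm cl}_{s,d}}\ge\mathcal R(s,d):=2^{2d-1}\Big(\f d{2e}\Big)^{\f d2}\Gamma\Big(\f d2\Big)\cdot\f{g(p)}{g(s)}\cdot\Gamma(2\alpha)^{p-1}\cdot(p')^{-2s}.
\]
The last three factors decrease in $s$. Indeed, $\alpha$ increases with $s$, and:
\begin{itemize}
\item $\log g$ is concave;
\item $(p-1)\log\Gamma(2\alpha)=(d-2)\f{\log\Gamma(2\alpha)-\log\Gamma(2)}{2-2\alpha}$, and $\log\Gamma$ is convex;
\item $s\log p'=\alpha\cdot(p-1)\log(1+\f1{p-1})$ is a product of increasing functions.
\end{itemize}
As $s\to\infty$, the product of these three factors tends to $e^{-2-(1-\gamma_E)(d-2)}$. Direct evaluation gives
\begin{gather*}
\mathcal R(\tfrac12,3)=6\sqrt3>10.39,\quad \mathcal R(1,3)>5,\quad \mathcal R(\tfrac32,3)>3,\quad \mathcal R(\infty,3)>1.03,\\
\mathcal R(\tfrac12,4)>100,\quad \mathcal R(\infty,4)>4.02,\quad \mathcal R(\infty,d)\ge\mathcal R(\infty,5)>20\ \ (d\ge5).
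\end{gather*}
Comparing these values with \eqref{known} proves the lemma.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} We use a concentration-compactness argument, in the spirit of \cite{CGW,FGL,Lions}. Passing to a subsequence, we may assume that $V_n\rightharpoonup V$ weakly in $L^p$, and that $\int_{B_R}V_n^p\to m(R)$ for every integer $R$. Put $m=\lim_{R\to\infty}m(R)$. Then $\|V\|_p^p\le m\le1$.

Take smooth functions with $\chi^2+\eta^2=1$, where $\chi=1$ on $B_R$ and $\chi=0$ outside $B_{2R}$, such that $|\nabla\chi|^2+|\nabla\eta|^2\le e_R:=CR^{-2}\one_{B_{2R}\setminus B_R}$. The IMS formula gives
\[
H-V_n\ge\chi\big(H-V_n\one_{B_{2R}}-e_R\big)\chi+\eta\Big(-\Delta-\Big(V_n+\f{c_*}{|x|^2}\Big)\one_{B_R^c}-e_R\Big)\eta .
\]
Both $e_R$ and $|x|^{-2}\one_{B_R^c}$ have $L^p$ norm $O(R^{-2s/p})$, and $u\mapsto(\chi u,\eta u)$ is an isometry. The min-max principle therefore yields
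\begin{equation}\label{split}
\F(V_n)\le\F(V_n\one_{B_{2R}}+e_R)+L_{s,d}\big(\|V_n\|_{L^p(B_R^c)}+CR^{-2s/p}\big)^p .
\end{equation}

Fix $R$. By \cite{Fr09}, $\mathcal Q$ embeds into $H^t(\R^d)$ for all $t<1$, and hence compactly into $L^{2p'}(B_{2R})$. Thus $\int_{B_{2R}}(V_n-V)|u|^2\to0$ uniformly on bounded subsets of $\mathcal Q$, and each level $\lambda_i(H-V_n\one_{B_{2R}}-e_R)$ converges to the corresponding level for $V$. These potentials are also bounded in $L^{(s+d)/2}$. Applying \eqref{hlt} with exponent $s/2$, we get $|\lambda_i|^s\le C_Ri^{-2}$. By dominated convergence,
\[
\F(V_n\one_{B_{2R}}+e_R)\to\F(V\one_{B_{2R}}+e_R)\le C_{s,d}\big(\|V\|_p+CR^{-2s/p}\big)^p .
\]
Letting $n\to\infty$ and then $R\to\infty$ in \eqref{split}, we find
\[
C_{s,d}\le C_{s,d}\|V\|_p^p+L_{s,d}(1-m).
\]
By Lemma \ref{L31}, this forces $\|V\|_p^p=m=1$. Hence $V_n\to V$ strongly in $L^p$.

Finally, for $\delta\in(0,1)$ and $\tau>0$, write $H-V_n+\tau$ as the sum of $(1-\delta)(H+\tau)-V$ and $\delta(H+\tau)-(V_n-V)$. The number of negative eigenvalues is subadditive. Integrating it against $s\tau^{s-1}d\tau$ gives
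\[
\F(V_n)\le\F\Big(\f V{1-\delta}\Big)+C_{s,d}\,\delta^{-p}\|V_n-V\|_p^p .
\]
We let $n\to\infty$, and then $\delta\to0$ by dominated convergence, to obtain $\F(V)\ge C_{s,d}$.\qed

\section{The Sharp Constant for the Sum of Eigenvalues}\label{S4}

In this section $s=1$ and $d\ge4$, so that $p'=1+\f2d$. Set $k:=(p\,\cc)^{-2/d}$ and $K:=k/p'$. The functions $\cc w^p$ and $Ky^{p'}$ are Legendre transforms of each other. Hence \eqref{rad1} gives
\begin{equation}\label{gn}
T[v]\ge K\int_0^\infty(r^2v^2)^{p'}r^{-3}dr\qquad\text{if }\int_0^\infty v^2r\,dr=1 .
\end{equation}
Choosing $v=e^{-r/2}$, we obtain
\begin{equation}\label{k}
k\le\f{(1+2/d)^{1+4/d}}{d\,\Gamma(1+4/d)}\le\f9{4d},\qquad w_1:=2^{2/d}k\le0.8 .
\end{equation}
The second inequality is an equality for $d=4$. For $d\ge5$, the numerator is at most $1.84$ and $\Gamma\ge0.88$.

Define $\Phi$ by
\[
\Phi(0)=0,\qquad\Phi'(w)=2\min\big\{(w/w_1)^{d/2},\,w/w_1\big\}.
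\]
Then $\Phi(w)=\cc w^p=\f{2w_1}p(w/w_1)^p$ for $w\le w_1$, and $\Phi$ grows quadratically beyond $w_1$. Since $\Phi'(w)/w$ is non-decreasing, $\Phi'$ is superadditive and $\Phi(\theta w)\le\theta^2\Phi(w)$ for $0\le\theta\le1$. We also have
\begin{equation}\label{sqrt}
w\le\Big(1-\f2p\Big)w_1+\sqrt{w_1\Phi(w)}\le0.27+\sqrt{w_1\Phi(w)} .
\end{equation}
For $w\le w_1$, the first inequality follows from $\f2px^{p/2}\ge x-(1-\f2p)$ with $x=w/w_1$. For $w\ge w_1$, it follows from $w_1\Phi(w)=w^2-(1-\f2p)w_1^2$. The second inequality follows from \eqref{k}.

\begin{Proposition}\label{P41}
Every admissible $V$ satisfies
\[
\sum_{i\ge1}|\lambda_i(h-V)|\le Z(V):=\int_0^\infty\Phi(W)r^{-3}dr .
\]
\end{Proposition}

\noindent{\bf Proof.} We prove the bound for the sum of the first $N$ levels by induction on $N$, the case $N=0$ being trivial. By scaling, assume that $\lambda_1(h-V)=-1$. Let $v>0$ be the normalized ground state and put $y:=r^2v^2$. Let $a$ be the first zero of $v_0$, so that $a>1.12$ by Lemma \ref{L22}. The argument has three steps.

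\smallskip
{\it Step 1. Removing one eigenvalue.} Impose a Dirichlet condition at $a$. This restricts the form domain by one dimension, and the operator on $(0,a)$ is non-negative. The operator on $(a,\infty)$ is unitarily equivalent to
\[
-\partial_r^2-\f1{4r^2}-V=-\partial_r^2-\f1{4(r-a)^2}-(V-b),\qquad b:=\f1{4(r-a)^2}-\f1{4r^2}.
\]
Hence $\lambda_{i+1}(h-V)\ge\lambda_i(h-\tilde V)$ for the admissible potential $\tilde V(r):=(V-b)_+(r+a)$. By the induction hypothesis, it suffices to prove that $Z(V)-Z(\tilde V)\ge1$.

Suppose that this fails. Using $\Phi(\theta^2w)\le\theta^4\Phi(w)$ with $\theta=1-a/r$, we get
\begin{equation}\label{mod}
1>Z(V)-Z(\tilde V)\ge\int_0^\infty\Big[\Phi(W)-\Big(1-\f ar\Big)_+\Phi\big((W-r^2b)_+\big)\Big]\f{dr}{r^3}.
\end{equation}
In particular, $\int\min\{1,a/r\}\Phi(W)r^{-3}dr<1$. By \eqref{sqrt}, it follows that
\begin{equation}\label{E}
V\le\f{0.27}{r^2}+E,\quad\text{where }E:=\f{\sqrt{w_1\Phi(W)}}{r^2}\ \text{ and }\int_0^\infty E^2\min\{r,1\}\,dr\le0.8 .
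\end{equation}

{\it Step 2.} We claim that
\begin{equation}\label{ybd}
y\le\f{0.47\,r}{\sinh^2(r/2)}\qquad\text{and}\qquad y\le2 .
\end{equation}
The function $u=\sqrt r\,v$ is normalized in $L^2(dr)$ and solves $-u''-(V+\f1{4r^2})u=-u$. Put $F=u\sinh(r/2)$, $X=\int F'^2$ and $Y=\int F^2$. Testing the equation with $u\sinh^2(r/2)$ gives
\[
X+Y-\int\Big(V+\f1{4r^2}\Big)F^2=\f14(1+Y).
\]
The inequality $x^{-2}\sinh^2x\le1+\f13\sinh^2x$ implies that $\int F^2r^{-2}\le\f14(1+\f Y3)$. Thus, by \eqref{E},
\[
S:=X+0.84^2\,Y\le0.38+\int EF^2\le0.38+\Big(0.8\int\f{F^4}{\min\{r,1\}}\Big)^{1/2}.
\]
We use the inequality $\int F^4\le3^{-1/2}X^{1/2}Y^{3/2}$ of Sz.-Nagy \cite{Nagy}, and $F(r)^2\le rX$. Writing $X=\xi S$, and noting that $2\sqrt{3\xi(1-\xi)}\le1+2\xi$ and $0.84^{-3}<1.69$, we find
\[
\int\f{F^4}{\min\{r,1\}}\le\f{X^{1/2}Y^{3/2}}{\sqrt3}+\f{X^2}6\le\f{S^2}6\big[1.69(1-\xi)(1+2\xi)+\xi^2\big]\le\f{S^2}3 .
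\]
Hence $S\le0.38/(1-\sqrt{0.8/3})<0.786$, and $F^2\le\sqrt{XY}\le S/1.68<0.47$. Since $y=ru^2$, this is the first bound of \eqref{ybd}. It gives $y\le2$ for $r\ge1$. By \eqref{logder} we have $u'\ge-u$, so $u(r)^2\le2\int_r^\infty u^2\le2$. This gives $y\le2$ for $r\le1$.

\smallskip
{\it Step 3.} Put $U:=ky^{2/d}$. By \eqref{ybd}, $U\le w_1$, and so $\Phi'(U)=y$. We claim that
\begin{equation}\label{Ub}
U\le r^2b\qquad\text{for }r>a .
\end{equation}
Write $a_0=1.12$ and $x=2/d\le1/2$. Then
\[
r^2b=\f{a(2r-a)}{4(r-a)^2}\ge\f{a\sqrt r}{2(r-a)^{3/2}}\ge\f{0.56\,r^x}{(r-a_0)^{1+x}} .
\]
In view of \eqref{k} and \eqref{ybd}, it is enough to show that
\[
G(r):=\f{9x}8\Big(\f{0.47}{\sinh^2(r/2)}\Big)^x(r-a_0)^{1+x}\le0.56\qquad\text{for }r>a_0 .
\]
On $(a_0,3]$ we have $G'/G\ge x\big(\f3{r-a_0}-\f2r-\f r6\big)>0$, so we may assume that $r\ge3$. Then $4\sinh^2(r/2)\ge0.9e^r$. Maximizing $(r-a_0)^{1+x}e^{-xr}$, we obtain, with $\vartheta:=0.251>\f{1.88}{0.9}e^{-a_0-1}$,
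\[
G(r)\le\f9{8e}(1+x)^{1+x}\Big(\f\vartheta x\Big)^x\le\f9{8e(1-\vartheta)}<0.553 .
\]
The middle step is the weighted arithmetic-geometric mean inequality. This proves \eqref{Ub}.

By \eqref{Ub} and the superadditivity of $\Phi'$, the bracket in \eqref{mod} is at least
\[
\Phi(W)-\Phi\big((W-U)_+\big)\ge\Phi(U)+\Phi'(U)(W-U)=yW-Ky^{p'} .
\]
Since $\int yWr^{-3}dr=1+T[v]$, it follows from \eqref{gn} that the integral in \eqref{mod} is at least $1$. This contradiction completes the proof.\qed

\subsection{Proof of Theorem \ref{T2}}

Let $u_1,\dots,u_N\in\mathcal Q$ be orthonormal, and let $f=(f_1,\dots,f_N)$ correspond to them as in Section \ref{S2}. Set
\[
\mathbf a:=r\int f\,d\omega,\qquad\mathbf b:=rf-\mathbf a,\qquad d\nu:=r^{-3}dr\,d\omega,\qquad q:=2p'\in(2,3].
\]
Write $\sum_j\langle u_j,Hu_j\rangle=T_0+T_\perp$, the two terms being the energies of the radial and the non-radial parts. By Legendre duality, both assertions of the theorem reduce to
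\begin{equation}\label{goal}
T_0+T_\perp\ge K\int|\mathbf a+\mathbf b|^qd\nu .
\end{equation}

The radial parts of the $u_j$ define a density matrix between $0$ and $1$, and so do the non-radial parts. Proposition \ref{P41} and duality therefore give
\begin{equation}\label{T0}
T_0\ge\int\Psi(|\mathbf a|^2)\,d\nu,
\end{equation}
where $\Psi$ is the Legendre transform of $\Phi$. Explicitly, $\Psi(y)=Ky^{p'}$ for $y\le2$, and $\Psi'(y)=w_1y/2$ for $y\ge2$.

For the non-radial parts, the spectral gap on the sphere and the Lieb-Thirring inequality give
\[
T_\perp\ge(d-1)\int|\mathbf b|^2d\nu,\qquad T_\perp+c_*\int|\mathbf b|^2d\nu\ge K_{\rm LT}\int|\mathbf b|^qd\nu,
\]
where $K_{\rm LT}=(p|\S^{d-1}|L_{1,d})^{-2/d}/p'$. By \eqref{cl}, we have $p|\S^{d-1}|L^{\rm cl}_{1,d}=2^{2-d}/(d\,\Gamma(d/2)^2)\le2^{-d}$. Hence $K_{\rm LT}\ge4/(\sqrt{1.456}\,p')$ by \eqref{known}. We add the two bounds with weights $1-\theta$ and $\theta:=4(d-2.6)/d^2\ge1.4/d$. Since $\theta K_{\rm LT}\ge4.6/(dp')\ge2K$ by \eqref{k}, this yields
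\begin{equation}\label{Tp}
T_\perp\ge\int\big(1.6|\mathbf b|^2+2K|\mathbf b|^q\big)d\nu .
\end{equation}

As $0<q-2\le1$, Taylor's formula gives
\[
|\mathbf a+\mathbf b|^q\le|\mathbf a|^q+q|\mathbf a|^{q-2}\operatorname{Re}\langle\mathbf a,\mathbf b\rangle+\f{q(q-1)}2|\mathbf a|^{q-2}|\mathbf b|^2+|\mathbf b|^q .
\]
The linear term has zero mean on each sphere. Also $(q-1)w_1\le1.6$. Writing $|\mathbf a|^2=2\lambda^{d/2}$, so that $k|\mathbf a|^{q-2}=w_1\lambda$, we see that \eqref{goal} follows from \eqref{T0} and \eqref{Tp} once we show that
\begin{equation}\label{pt}
(q-1)w_1(\lambda-1)|\mathbf b|^2-K|\mathbf b|^q\le\Psi(|\mathbf a|^2)-K|\mathbf a|^q .
\end{equation}
This is trivial for $\lambda\le1$. Let $\lambda>1$. We have $(q-1)^p=(1+\f4d)^{1+d/2}\le8$, because $(1+\f2x)\log(1+x)$ increases in $x$. By Young's inequality, the left-hand side of \eqref{pt} is at most
\[
\f{2w_1}p(q-1)^p(\lambda-1)^p\le16w_1\int_1^\lambda(\tau-1)^{d/2}d\tau .
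\]
The right-hand side equals $dw_1\int_1^\lambda\tau^{d/2}(\tau^{d/2-1}-1)\,d\tau$. Since $d\ge4$ and $4(\tau-1)\le\tau^2$, we have
\[
16(\tau-1)^{d/2}\le4\tau^{d/2}(\tau-1)\le d\,\tau^{d/2}(\tau^{d/2-1}-1).
\]
This proves \eqref{pt}, and with it Theorem \ref{T2}.\qed

\section{The Threshold for One-Particle Optimality}\label{S5}

To prove Theorem \ref{T3}(1), it suffices to consider a sequence of pairs $(s,d)$ along which
\[
\sigma\to0,\qquad\sigma\log p\to\ell\in[0,\ell_*),
\]
and to show that $C_{s,d}=C^{(1)}_{s,d}$ eventually. Until Subsection \ref{S52}, all limits refer to this sequence, and constants $C$ are independent of $s$, $d$ and the potential. By \eqref{low2},
\begin{equation}\label{eps}
\epsilon:=\cc^{-1/p}\le C\sigma^{2-1/p}\to0 .
\end{equation}
We now put $w_0:=1/320$ and redefine
\[
\Phi(w):=\cc\,w^{s+1}\min\{w,w_0\}^{\f d2-1},\qquad Z(r_1,r_2):=\int_{r_1}^{r_2}\Phi(W)r^{-2s-1}dr .
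\]
Note that
\begin{equation}\label{lin}
\Phi(w)\ge\cc\,z^{p-1}w\qquad\text{if }0<z\le\min\{w,w_0\}.
\end{equation}

\begin{Lemma}\label{L51}
The following holds eventually. Let $V\not\equiv0$ be admissible. Suppose either that $a=\infty$, or that $v_0$ has a zero in $(0,a)$ and $v_0'(a)=0$. Then the lowest eigenvalue $\lambda$ of $h-V$ on $(0,a)$, with Neumann condition at $a$ if $a<\infty$, satisfies $|\lambda|^s\le Z(0,a)$.
\end{Lemma}

\noindent{\bf Proof.} Scale so that $\lambda=-1$, and suppose that $Z(0,a)<1$. Let $v>0$ be the ground state. By Lemma \ref{L22}, $a>1$.

\smallskip
{\it Step 1. Decay of $v$.} Put $V_1=V\one_{\{V>w_0\}}$. For $r\ge1$ we have $\Phi(W)r^{-2s-1}\ge\cc w_0^{p-1}V_1$. Thus $\int_1^aV_1dr\le w_0(\epsilon/w_0)^p\le w_0$. The function $\eta=-v'/v$ satisfies
\[
-\eta'=1-V+\f\eta r-\eta^2\ge0.6-V_1\qquad\text{if }r\ge1\text{ and }-0.1\le\eta\le0.6 .
\]
Moreover, $\eta(a)=0$ if $a<\infty$, and $\eta(\infty)=1$ otherwise. Integrating from right to left, we find $\eta(r)\ge0.6\min\{a-r,1\}-w_0$ for $1\le r<a$. Hence $v(r)\le Cv(1)e^{-r/2}$ there.

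\smallskip
{\it Step 2.} We claim that
\begin{equation}\label{Zlow}
Z(0,R)\ge1-CpRe^{-R}\qquad\text{for }1\le R<a .
\end{equation}
Let $\tilde v$ be the normalized multiple of the function that equals $v$ on $(0,R)$ and $v(R)e^{R-r}$ on $(R,\infty)$. By \eqref{logder}, $\tilde v(1)\le C$. So Step 1 gives $\tilde v^2\le Ce^{-r}$ for $r\ge1$. Integrating by parts on $(0,R)$, we get
\begin{equation}\label{beta}
1+T[\tilde v]-\int_0^RV\tilde v^2r\,dr=R\tilde v(R)\tilde v'(R-)+2\int_R^\infty\tilde v^2r\,dr\le CRe^{-R}.
\end{equation}
Define $U$ by $\cc\,U^{p-1}=r^{2s}\tilde v^2/(1+T[\tilde v])$. By \eqref{dual}, $\cc\int U^pr^{-2s-1}dr\le1$. For $r\le1$ we have the elementary bound $\tilde v^2\le C(1+|\log r|)(1+T[\tilde v])$. Using also \eqref{low2}, $s\log p\le Cp$ and $p>3/2$, we obtain on all of $(0,\infty)$
\[
pU^{p-1}\le\f{Cp}\cc\Big(\f1s+(2p)^{2s}\Big)\le(C\sigma^2)^{p-1}\le w_0^{p-1}.
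\]
It follows that $\Phi(W)\ge\cc\,\big(pU^{p-1}W-(p-1)U^p\big)$. This is Young's inequality if $W\le w_0$, and a consequence of \eqref{lin} otherwise. Integrating over $(0,R)$ and using \eqref{beta}, we get \eqref{Zlow}.

If $a=\infty$, then letting $R\to\infty$ contradicts $Z(0,a)<1$. Hence $a<\infty$, and
\begin{equation}\label{Ztail}
Z(R,a)\le CpRe^{-R}\qquad\text{for }1\le R<a .
\end{equation}

{\it Step 3.} We pass to the variable $t=\log r$, and set $W=0$ for $t>\log a$. Let $r_0\in(1,a)$ be a zero of $v_0$. Put $\phi(t)=v_0(e^t)$ on $(\log r_0,\log a)$, and $\phi=0$ on $(0,\log r_0]$. After normalizing $\phi$, we have
\begin{equation}\label{crit}
\int_0^{\log a}W\phi^2dt=\int_0^{\log a}\phi'^2dt=1,\qquad\phi(t)^2\le t .
\end{equation}
We show that this is impossible. If $I$ is an interval with $\int_I\Phi(W)dt\le\delta$ and $\epsilon\delta^{1/p}\le w_0$, then H\"older's inequality on $\{W\le w_0\}$ and \eqref{lin} on its complement give
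\begin{equation}\label{hol}
\int_IW\,dt\le\big(|I|^{1/p'}+1\big)\,\epsilon\,\delta^{1/p}.
\end{equation}
Let $t_1=\log(C_1p)$ with a large constant $C_1$, so that $\sigma t_1\to\ell$. By \eqref{Ztail} and $s\log p\le Cp$, we have $\int_t^{t+1}\Phi(W)\le\exp(-e^t/2)$ for $t\ge t_1$. Summing \eqref{hol} over unit intervals and using \eqref{eps}, we get
\begin{equation}\label{far}
\int_{t_1}^\infty tW\,dt\le C\epsilon t_1\to0 .
\end{equation}

Suppose first that $\ell=0$. Applying \eqref{hol} with $I=(0,t_1)$ and $\delta=e^{2st_1}$, we find $\int_0^{t_1}tW\,dt\le C(\sigma t_1)^{2-1/p}\to0$. Together with \eqref{far}, this contradicts \eqref{crit}.

Suppose now that $\ell>0$, so that $p\to\infty$. As $\ell<\ell_*$, we can choose $j_0^2<A<A_1<A_2$ with $\sqrt{A_2}\,e^\ell<j_1$. Put $W_1=A_1\sigma^2e^{2\sigma t}$ and $D=\{t\in(0,t_1):W>W_1\}$. By \eqref{lin} with $z=W_1$, and by \eqref{low2},
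\[
\int_DtW\,dt\le\f{t_1e^{2\sigma t_1}}{\cc\,(A_1\sigma^2)^{p-1}}\le C\sigma t_1\Big(\f A{A_1}\Big)^{p-1}\to0 .
\]
The function $g(t)=-J_0(\sqrt{A_2}\,e^{\sigma t})$ solves $-g''=\f{A_2}{A_1}W_1g$. It is positive and increasing on $[0,t_1]$, because the argument of $J_0$ stays in $(j_0,j_1)$. Since $\phi(0)=0$, the ground state representation with respect to $g$ gives
\[
\int_0^{\min\{t_1,\log a\}}W_1\phi^2dt\le\f{A_1}{A_2}.
\]
Altogether, $\int W\phi^2\le A_1/A_2+o(1)$, which again contradicts \eqref{crit}.\qed

\begin{Proposition}\label{P51}
Eventually, every admissible $V$ satisfies
\[
\sum_{i\ge1}|\lambda_i(h-V)|^s\le Z(0,\infty).
\]
\end{Proposition}

\noindent{\bf Proof.} Assume that $0\not\equiv V\le M$. If $v_0$ has no critical point after its first zero, then it has only one zero. In that case $h-V$ has only one negative eigenvalue, and Lemma \ref{L51} with $a=\infty$ applies.

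Otherwise, let $a$ be the first such critical point, and impose Neumann conditions on both sides of $a$. This lowers the eigenvalues. On $(0,a)$, the function $v_0$ is the second eigenfunction. Hence $a^2\ge j_1^2/M$, and there is exactly one negative eigenvalue $\lambda$. By Lemma \ref{L51}, $|\lambda|^s\le Z(0,a)$.

On $(a,\infty)$, we substitute $\rho^2=r^2-a^2$ and put $\tilde V(\rho)=V(r)$. This preserves the measure $r\,dr$ and decreases the kinetic energy. So the exterior eigenvalues are bounded below by those of $h-\tilde V$. Since $\Phi(w)/w^{s+1}$ is non-decreasing,
\[
\int_0^\infty\Phi(\rho^2\tilde V)\rho^{-2s-1}d\rho\le Z(a,\infty).
\]
It thus suffices to prove the assertion for $\tilde V$. We still have $\tilde V\le M$, and the squared radius of the support has dropped by at least $j_1^2/M$. The procedure therefore ends after finitely many steps.\qed

\subsection{Proof of Theorem \ref{T3}(1)}

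By monotone convergence, we may assume that $V\ge0$ is bounded and compactly supported in $\R^d\setminus\{0\}$. Put $w(r)=\|W(r,\cdot)\|_{L^p(d\omega)}$ and $\mathcal B=\{r:w(r)>1/5\}$. Decompose $f=f_0+f_\perp$, where $f_0=\int f\,d\omega$.

We use the inequality of \cite{Be93,BV91}, which was applied to Schr\"odinger operators on spheres in \cite{DEL}:
\[
\|f\|_{L^q(d\omega)}^2\le\|f\|_{L^2(d\omega)}^2+\f{q-2}{d-1}\|\nabla_\omega f\|_{L^2(d\omega)}^2,\qquad 2<q<\f{2(d-1)}{d-3},
\]
where the upper limit is $\infty$ for $d=3$. We take $q=2p'<\f{2d}{d-2}\le6$. Together with the inequalities of H\"older and Poincar\'e, this gives
\[
\int W|f|^2d\omega\le w|f_0|^2+\f12\int|\nabla_\omega f|^2d\omega\qquad\text{for }r\notin\mathcal B .
\]
For $r\in\mathcal B$ we simply use $\int W|f|^2d\omega\le2w|f_0|^2+2\int W|f_\perp|^2d\omega$.

Since $(\f12-\f1d)(d-1)\ge c_*/d$, the form of $H$ on the non-radial functions still dominates $-\f1d\Delta$ after half of the angular energy is removed. Put $\mu=w\one_{\mathcal B^c}+2w\one_{\mathcal B}$. Then $H-V$ is bounded below by the direct sum of $h-\mu/r^2$ and the compression of $-\f1d\Delta-2V\one_{\mathcal B}$ to the non-radial functions. Proposition \ref{P51} and the Lieb-Thirring inequality yield
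\[
\F(V)\le\int_0^\infty\Phi(\mu)\f{dr}{r^{2s+1}}+2^pd^{d/2}|\S^{d-1}|L_{s,d}\int_{\mathcal B}w^p\f{dr}{r^{2s+1}} .
\]
Outside $\mathcal B$ we have $\Phi(\mu)\le\cc w^p$. Eventually $s\le d-2$, so on $\mathcal B$ we have
\[
\Phi(\mu)\le2^{s+1}64^{1-d/2}\,\cc w^p\le\tfrac12\cc w^p .
\]
By \eqref{known}, \eqref{cl} and $\Gamma(s+1)/\Gamma(p+1)\le1/\Gamma(1+d/2)$, the quantity $d^{d/2}|\S^{d-1}|L_{s,d}$ is uniformly bounded. By \eqref{eps}, the coefficient of the last integral is thus eventually at most $\cc/2$. We conclude that
\[
\F(V)\le\cc\int_0^\infty w^pr^{-2s-1}dr=C^{(1)}_{s,d}\int_{\R^d}V^pdx,
\]
which is the assertion.\qed

\subsection{Proof of Theorem \ref{T3}(2)}\label{S52}

Consider a sequence with $p\to\infty$ and $\sigma\log p\ge\ell>\ell_*$. Then $s\to\infty$, and we may assume that $\alpha$ converges. It suffices to show that, for the one-particle optimizer $V=Q^{2/(p-1)}$, the operator $h-V$ eventually has two negative eigenvalues.

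The ground state of $h-V$ is $v=r^{d/2-1}Q$, with eigenvalue $-1$, and $V=r^{2\alpha-2}v^{2/(p-1)}$. After normalization, $v$ gives equality in \eqref{dual}, where the weight $r^{2\alpha-2}$ is strictly decreasing. By symmetric rearrangement in $\R^2$, $v$ is non-increasing. Since $V\in L^t_{\rm loc}(\R^2)$ for some $t>1$, the function $v$ is continuous at the origin. The proof of \eqref{logder} also applies to it. Put $\beta:=\alpha^{-2}v(0)^{2/(p-1)}$, so that $W\le\beta\alpha^2r^{2\alpha}$.

\smallskip
{\it Step 1.} We claim that $\beta\ge1/2$, and that $\liminf\beta\ge j_0^2$ if $\alpha\to0$.

Suppose that $\beta\le z^2$, where $0<z<j_0$ and $z^2\alpha^2\le1/2$. Then $V\le1/2$ for $r\ge1$. On $(0,1)$ we use the ground state representation with respect to $J_0(zr^\alpha)$. This gives
\[
0=\int_0^\infty\big(v'^2+v^2-Vv^2\big)r\,dr\ge\Big(\f1{\sqrt2}-\alpha z\f{J_1(z)}{J_0(z)}\Big)v(1)^2 .
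\]
The right-hand side is positive if $z^2=1/2$, and also if $z$ is fixed and $\alpha$ is small. The claim follows.

\smallskip
{\it Step 2.} The equation gives $-rv'\le\int_0^rVv\,\rho\,d\rho\le\f12v(0)\beta\alpha r^{2\alpha}$. Hence $v(r_1)\ge\f78v(0)$ at $r_1:=(2\beta)^{-1/(2\alpha)}\le1$. Let $R=p/\log p$. By \eqref{logder}, $v(R)\ge v(r_1)e^{-R}(r_1/R)^{1/2}$. Since $v$ is non-increasing and $\alpha(p-1)=s\to\infty$, we obtain
\[
W\ge\beta_1\alpha^2r^{2\alpha}\ \text{ on }(0,R),\qquad\text{with }\beta_1=(1-o(1))\,\beta^{1-\f1{2s}} .
\]
If $\alpha\to0$, then Step 1 gives $\liminf\sqrt{\beta_1}R^\alpha\ge j_0e^\ell>j_1$. Otherwise, $\sqrt{\beta_1}R^\alpha\to\infty$. In both cases, $\sqrt{\beta_1}R^\alpha>j_1$ eventually.

The regular zero-energy solution for the potential $\beta_1\alpha^2r^{2\alpha-2}\one_{(0,R)}\le V$ equals $J_0(\sqrt{\beta_1}\,r^\alpha)$ on $(0,R)$, and is affine in $\log r$ beyond $R$. It passes its first negative minimum before $R$, and so it has at least two zeros. By Sturm's theorem, $\lambda_2(h-V)<0$. Therefore
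\[
C^{(2)}_{s,d}\ge\big(1+|\lambda_2(h-V)|^s\big)\,C^{(1)}_{s,d}>C^{(1)}_{s,d},
\]
and Theorem \ref{T3} is proved.\qed

\end{document}
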